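\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
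\newcommand{\KL}{\mathrm{KL}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\ch}{ch}

\title[Tensor categories for affine Lie superalgebras]{Kazhdan--Lusztig tensor categories for affine Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B69, 17B67, 17B37, 18M15}

\begin{document}

\begin{abstract}
We prove the Kazhdan--Lusztig correspondence for affine Lie superalgebras at irrational levels. For $\g=\gl(m|n)$, $\sll(m|n)$ with $m\neq n$, $\osp(m|2n)$, $F(4)$ or $G(3)$, and for any shifted level $\kappa\notin\QQ$, we show that the $C_1$-cofinite weight modules for the affine vertex operator superalgebra of $\g$ form a braided tensor category equivalent to that of the finite-dimensional weight modules for $U_q(\g)$ at $q=e^{\pi i/\kappa}$. The same holds for $D(2,1;\alpha)$ when $\kappa\notin\QQ+\QQ\alpha$. In type I all complex weights are allowed, including those at which the Knizhnik--Zamolodchikov equations are resonant. The main step is a Drinfeld--Kohno theorem at numerical values of $\kappa$ for category $\cO$ of an arbitrary symmetrizable contragredient Lie superalgebra.
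\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Affine Lie algebras and quantum groups give two descriptions of the same braid group representations. One uses the monodromy of the Knizhnik--Zamolodchikov (KZ) equations, and the other uses an $R$-matrix. Kohno and Drinfeld established this over formal power series \cite{Ko,Dr}. Kazhdan and Lusztig \cite{KL} then obtained equivalences of braided tensor categories at numerical levels, including all irrational ones (see also \cite{NT}). The analogous correspondence for Lie superalgebras is expected from supergroup Chern--Simons theory \cite{MW}, and quantum supergroups take the place of quantum groups in the Gaiotto conjectures of geometric Langlands theory \cite{BFT}.

So far the super correspondence has been known mainly in formal form. Geer \cite{Ge} extended Etingof--Kazhdan quantization \cite{EK1,EK2} to Lie superalgebras and deduced a Drinfeld--Kohno theorem over $\CC[[\hbar]]$. This does not decide what happens at a given level. At numerical levels, the tensor category for $\gl(1|1)$ was constructed in \cite{CMY} and identified with a quantum supergroup category in \cite{CLR}, and the semisimple case $\osp(1|2n)$ was studied in \cite{CGL}. Related recent work treats $W$-algebras of simply-laced Lie algebras at irrational levels \cite{CDN} and the relation of affine $\sll_2$ to quantum $\sll(2|1)$ \cite{CL}. There is now also a general rigidity theorem for categories of $C_1$-cofinite modules \cite{Mc}, but it does not identify these categories. To our knowledge, the correspondence for general $\g$ has remained open.

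Three things distinguish the super case. The categories are usually non-semisimple at every level. The quantum groups satisfy higher Serre relations which depend on the type and on the Borel subalgebra. Finally, in type I the highest weights vary continuously, so that at any irrational level some of the KZ equations are resonant.

In this paper we resolve these difficulties uniformly. Let $\g$ be one of
\begin{equation}\label{eqn:list}
\gl(m|n),\quad \sll(m|n)\ (m\neq n),\quad \osp(m|2n),\quad F(4),\quad G(3),\quad D(2,1;\alpha),
\end{equation}
where $m,n\geq1$. Normalize the invariant form so that its values on the roots lie in $\QQ$, or in $\QQ+\QQ\alpha$ in the last case. Let $V^\kappa(\g)$ be the universal affine vertex operator superalgebra at shifted level $\kappa=k+h^\vee$. Let $\KL^\kappa(\g)$ be its category of $C_1$-cofinite modules with semisimple action of the Cartan subalgebra. On the quantum side, set $q=e^{\pi i/\kappa}$, and let $\cC_q(\g)$ be the category of finite-dimensional weight modules for $U_q(\g)$ whose weights are integral on the even coroots. Our main result is:

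\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $\g$ be as in \eqref{eqn:list}. Assume that $\kappa\notin\QQ$, and that $\kappa\notin\QQ+\QQ\alpha$ if $\g=D(2,1;\alpha)$. Then $\KL^\kappa(\g)$ has the vertex algebraic braided tensor category structure of \cite{HLZ}, and there is a braided tensor equivalence
\[
\KL^\kappa(\g)\simeq\cC_q(\g).
\]
\end{theorem}

For most $\g$, the set of levels in this theorem is the largest possible. When $\g$ is simple and has even roots of both positive and negative squared length, no such equivalence exists at a rational level (Remark \ref{rem:sharp}).

We draw on the work of Creutzig, McRae, Orosz Hunziker, and Yang on the $N=1$ super Virasoro algebra \cite{CMOY}. We use their criterion for the existence of tensor structure, and our method for determining it has some resemblance to theirs. Instead of solving high-order differential equations, they induce to an extension algebra and transport tensor structure along the induction functor. They do this for generic parameters, and afterwards pass from generic parameters to special ones.

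For us the extension is the dual Verma module $A$ of highest weight zero, which plays the role of the Wakimoto free field algebra. It is a commutative algebra in the Drinfeld category $\cD_\Lambda$, that is, in category $\cO$ with weights in a group $\Lambda$ and with the KZ associator. Induction to $A$ yields:

\begin{theorem}[Theorem \ref{thm:DK}]\label{intro:DK}
Let $\g$ be a symmetrizable contragredient Lie superalgebra, not necessarily finite dimensional, with root lattice $Q$. Let $\Lambda\supset Q$ be a group of weights such that the group generated by $(Q,\Lambda)$ contains no non-zero integer multiple of $\kappa$. Then there is a character-preserving braided tensor equivalence from $\cD_\Lambda$ to category $\cO$ of $U_q(\g)$ with weights in $\Lambda$.
\end{theorem}

The functor in this theorem is essentially that of Etingof and Kazhdan \cite{EK1,EK2}; for Kac--Moody algebras and generic parameters, see also \cite{Va}. Our description of it follows \cite{CLR}, where induction to a commutative algebra is lifted to a relative Drinfeld center using \cite{Sch}. The new point is that at a numerical level, both the invertibility of the tensor structure and the fullness of the functor reduce to Lemma \ref{lem:KZ}. This lemma says that certain single-valued solutions of the KZ equation are constant. We never compute a connection coefficient or verify a Serre relation.

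In type I, no single group $\Lambda$ as in Theorem \ref{intro:DK} contains all the weights, and the Drinfeld category is not defined on all of them. Our passage from generic to special weights is categorical. Proposition \ref{prop:extension} shows that compatible equivalences on all non-resonant weight groups extend to the whole category. Its proof is modeled on Weil's construction of a group from a generically defined group law, and on the description of graded tensor categories by invertible bimodule categories in \cite{ENO}.

We close the introduction with some cases that are not covered here. For $\sll(n|1)$, $\osp(2|2n)$, and $\osp(1|2n)$, all even roots have squared length of the same sign, and one expects an equivalence with a divided power quantum group at negative rational levels. For the other superalgebras, the natural problem at rational levels concerns the simple quotient of $V^\kappa(\g)$. We also do not treat $\mathfrak{psl}(n|n)$, for which $\gl(n|n)$ is the contragredient substitute. Finally, it would be interesting to combine Theorem \ref{intro:main} with quantum Hamiltonian reduction to describe tensor categories for the $N=2,3,4$ superconformal algebras.

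\section{Preliminaries}

In this section, we recall contragredient Lie superalgebras, quantum doubles, and the Drinfeld category. We fix $\kappa\in\CC^\times$ and write $q^x=e^{\pi ix/\kappa}$. All morphisms are even, and operators on tensor products obey the Koszul sign rule. We denote the signed flip by $\mathsf{s}$.

\subsection{Contragredient Lie superalgebras and their representations}

Let $\h$ be a finite-dimensional vector space with a non-degenerate symmetric bilinear form. Let $\alpha_1,\dots,\alpha_r\in\h^*$ be linearly independent, each with an assigned parity, and let $h_i\in\h$ correspond to $\alpha_i$ under the form. The symmetrizable contragredient Lie superalgebra $\g=\n_-\oplus\h\oplus\n_+$ is generated by the abelian subalgebra $\h$ and elements $x_i^\pm$ of weights $\pm\alpha_i$ with $[x_i^+,x_j^-]=\delta_{ij}h_i$, modulo the largest ideal that meets $\h$ trivially. The form extends to an even non-degenerate invariant form on $\g$. All superalgebras in \eqref{eqn:list} arise in this way, for any choice of simple roots \cite{Ka,Mu}.

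Let $Q$ be the root lattice, let $Q_+=\sum_i\ZZ_{\geq0}\alpha_i$, and choose $\rho\in\h^*$ with $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$.

\begin{defn}
For a subgroup $\Lambda\subset\h^*$ containing $Q$, let $\Gamma\subset\CC$ be the additive group generated by all $(\beta,\lambda)$ with $\beta\in Q$ and $\lambda\in\Lambda$. We call $\Lambda$ \textit{non-resonant} if $\Gamma\cap\ZZ\kappa=0$.
\end{defn}

To keep parity reversals out of the notation, we count the parity of a vector as part of its weight. Thus weights lie in $\Lambda\times\ZZ/2\ZZ$, and $Q$ is embedded in this group using the parities of the $\alpha_i$. We set
\[
\chi(\lambda,\mu)=(-1)^{|\lambda||\mu|}q^{(\lambda,\mu)}.
\]
A weight-graded space is \textit{bounded} if its weight spaces are finite dimensional and its weights lie in finitely many cones $\lambda-Q_+$. Let $\cO_\Lambda$ be the category of bounded weight modules for $\g$ with weights in $\Lambda$. It is closed under tensor products. A \textit{singular vector} is a vector annihilated by $\n_+$.

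The Casimir operator $C$ is a natural endomorphism of the objects of $\cO_\Lambda$, acting by $(\lambda,\lambda+2\rho)$ on singular vectors of weight $\lambda$. The invariant tensor $\Omega$ acts on $X\otimes Y$ by
\begin{equation}\label{eqn:Omega}
2\Omega=C_{X\otimes Y}-C_X\otimes\id-\id\otimes C_Y.
\end{equation}
On a tensor product of singular vectors of weights $\lambda$ and $\mu$, it acts by $(\lambda,\mu)$.

\begin{lemma}\label{lem:spectrum}
Suppose that $X,Y\in\cO_\Lambda$ have weights in $\lambda+Q$ and $\mu+Q$, respectively. Then the eigenvalues of $C_X$ lie in $(\lambda,\lambda+2\rho)+2\Gamma$, and those of $\Omega$ on $X\otimes Y$ lie in $(\lambda,\mu)+\Gamma$.
\end{lemma}
\begin{proof}
Each generalized eigenspace of $C_X$ is a submodule, so it contains a singular vector, say of weight $\lambda+\beta$ with $\beta=\sum_i n_i\alpha_i$. The eigenvalue then differs from $(\lambda,\lambda+2\rho)$ by
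\[
2(\beta,\lambda)+\sum_i n_i(n_i+1)(\alpha_i,\alpha_i)+2\sum_{i<j}n_in_j(\alpha_i,\alpha_j)\in2\Gamma.
\]
The second claim follows because the three operators on the right side of \eqref{eqn:Omega} commute.
\end{proof}

Let $M_\lambda$ be the Verma module, with highest-weight vector $w_\lambda$. Let $A_\lambda$ be the dual Verma module, coinduced in the graded sense from $\h\oplus\n_-$, with highest-weight vector $v_\lambda$. These two modules have the same character, and
\begin{equation}\label{eqn:Frobenius}
\Hom_\g(M_\lambda,X)=X^{\n_+}_\lambda,\qquad \Hom_\g(X,A_\lambda)=(X/\n_-X)_\lambda^*.
\end{equation}
As an $\n_+$-module, $A_\lambda$ is a shift of the graded dual of $U(\n_+)$. So it is injective among graded $\n_+$-modules, and $A_\lambda^{\n_+}=\CC v_\lambda$. Convolution gives $\g$-module maps
\[
m_{\lambda,\mu}:A_\lambda\otimes A_\mu\longrightarrow A_{\lambda+\mu},\qquad v_\lambda\otimes v_\mu\longmapsto v_{\lambda+\mu}.
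\]
In the category of vector superspaces, these maps make $A:=A_0$ a commutative algebra with unit $v_0$, and they make $A_\lambda$ a free $A$-module on $v_\lambda$.

\subsection{Quantum doubles and quantum supergroups}\label{subsec:doubles}

Let $N=\bigoplus_{\beta\in Q_+}N_{-\beta}$ be a graded algebra with finite-dimensional components and $N_0=\CC$. We call $N$ a \textit{twisted bialgebra} if it has a graded coassociative counital coproduct $\Delta(u)=\sum u'\otimes u''$ such that the formula
\begin{equation}\label{eqn:twisted}
u(y\otimes z)=\sum\chi(\lambda,\beta'')\,u'y\otimes u''z\qquad(y\in Y_\lambda,\ u''\in N_{-\beta''})
\end{equation}
defines an action on the tensor product of any two bounded graded $N$-modules $Y$ and $Z$. Equivalently, $N$ is a connected Hopf algebra in graded spaces with the braiding given by $\chi^{-1}$. Let $\Mod(N)$ be the monoidal category of bounded graded $N$-modules, and let $\CC_\lambda$ denote its one-dimensional objects.

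Let $\cZ(N)$ be the \textit{relative center} of $\Mod(N)$. Its objects are modules $Y$ with a half-braiding $\sigma_Z:Z\otimes Y\to Y\otimes Z$ such that
\begin{equation}\label{eqn:relative}
\sigma_{\CC_\lambda}(v\otimes y)=\chi(\lambda,\mu)\,y\otimes v\qquad(y\in Y_\mu).
\end{equation}
We recall the standard description of this braided category by the quantum double \cite{Ma,La}. Choose a homogeneous basis $\{u_a\}$ of $N$. Naturality gives
\[
\sigma=\mathsf{s}\circ\Theta\circ q^{\Omega_0},\qquad \Theta=\sum_a u_a\otimes u^a,
\]
where $\Omega_0$ is the pairing of weights and the $u^a$ are operators on $Y$. Multiplicativity of $\sigma$ says that the $u^a$ define an action of the graded dual algebra $N^+$. The $N$-linearity of $\sigma$ is the cross relation of the double. Thus $\cZ(N)$ is the category of bounded graded modules for the double of $N$. Call a vector in such a module singular if the augmentation ideal of $N^+$ annihilates it. The triangular decomposition of the double has two consequences:
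\begin{enumerate}
\item[(D1)] An object of $\cZ(N)$ that is free over $N$ on one generator of weight $\lambda$ is a Verma module. That is, morphisms out of it correspond to singular vectors of weight $\lambda$.
\item[(D2)] The forgetful functor $\cZ(N)\to\Mod(N)$ has a right adjoint $\Coind$. As a graded $N^+$-module, $\Coind(Z)\cong(N^+)^*\otimes Z$, where $(N^+)^*$ is the graded dual.
\end{enumerate}

There is a unique twisted bialgebra $N$ such that each $N_{-\alpha_i}=\CC f_i$ is one dimensional and both $N$ and $N^+$ are generated in height one. This is the Nichols algebra $U_q^-$, the quotient of the free algebra on the $f_i$ by the radical of its Hopf pairing \cite{AS}. Its double is the quantum supergroup $U_q(\g)$, as constructed in \cite{Ya}. Writing $\Theta=1+\sum_i f_i\otimes e_i+\cdots$, and letting $K_i$ act by $q^{(\alpha_i,\lambda)}$ on weight $\lambda$, our conventions are
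\[
[e_i,f_j]=\delta_{ij}(K_i-K_i^{-1}),\quad \Delta(e_i)=e_i\otimes K_i^{-1}+1\otimes e_i,\quad\Delta(f_i)=f_i\otimes1+K_i\otimes f_i.
\]
Rescaling the $e_i$ gives the usual normalization. Hence $\cO_{q,\Lambda}:=\cZ(U_q^-)$ is category $\cO$ of $U_q(\g)$ with weights in $\Lambda$, braided by the universal $R$-matrix.

\subsection{The Drinfeld category}\label{subsec:Drinfeld}

Let $S$ and $R$ be operators on a finite-dimensional vector space, and assume that neither has two eigenvalues differing by a non-zero integer. The equation
\begin{equation}\label{eqn:KZ}
\Psi'(z)=\left(\frac{S}{z}+\frac{R}{z-1}\right)\Psi(z)
\end{equation}
has unique fundamental solutions on $(0,1)$ of the form
\[
\Psi_0=H_0(z)z^S,\qquad\Psi_1=H_1(z)(1-z)^R,\qquad H_0(0)=H_1(1)=\id.
\]
Here $H_0$ is holomorphic and invertible on $\CC\setminus[1,\infty)$, and so is $H_1$ on $\CC\setminus(-\infty,0]$. Set $\Phi(S,R)=\Psi_1^{-1}\Psi_0$. This operator fixes every common eigenvector of $S$ and $R$.

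For non-resonant $\Lambda$, the \textit{Drinfeld category} $\cD_\Lambda$ is $\cO_\Lambda$ with its usual tensor product and with
\[
\Phi=\Phi(-\Omega_{12}/\kappa,-\Omega_{23}/\kappa):(X\otimes Y)\otimes Z\to X\otimes(Y\otimes Z),\qquad c_{X,Y}=\mathsf{s}\circ e^{\pi i\Omega/\kappa}.
\]
To define $\Phi$, decompose each module according to $Q$-cosets and apply Lemma \ref{lem:spectrum} on each weight space. The pentagon and hexagon identities hold as power series in $1/\kappa$ \cite{Dr}. (Either sign is allowed in the exponent of $c$, since changing it reverses the braiding.) On a given weight space they are identities between meromorphic functions of $1/\kappa$, so they hold for our $\kappa$ as well. Note that $\Phi$ fixes tensor products of three singular vectors.

The following lemma is the only further information on $\Phi$ that we will need.

\begin{lemma}\label{lem:KZ}
Suppose that the eigenvalues of $S$, $R$, and $S+R$ lie in a subgroup of $\CC$ which meets $\ZZ$ trivially, and let $\Phi=\Phi(S,R)$.
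\begin{enumerate}
\item If linear maps $\psi_0$, $\psi_1$ satisfy $\psi_0S=0$, $\psi_1R=0$, and $\psi_0=\psi_1\Phi$, then $\psi_0=\psi_1$.
\item If a subspace $E$ satisfies $SE\subset E$ and $R\Phi E=0$, then $RE=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), set $\psi=\psi_0\Psi_0^{-1}=\psi_1\Psi_1^{-1}$. Then $\psi=\psi_0H_0^{-1}=\psi_1H_1^{-1}$, so $\psi$ is entire. It solves $\psi'=-\psi\,(S/z+R/(z-1))$, which has a regular singularity at $\infty$, so it is a polynomial. If $\psi$ is non-zero of degree $d$, its leading coefficient shows that $-d$ is an eigenvalue of $S+R$. Hence $\psi$ is constant, and $\psi_0=\psi(0)=\psi(1)=\psi_1$.

For (2), let $H=H_0|_E$. If $u\in E$, then $z^{-S}u\in E$, and therefore
\[
H(z)u=H_1(z)(1-z)^R\Phi z^{-S}u=H_1(z)\Phi z^{-S}u.
\]
Thus $H$ is entire. It satisfies
\[
H'=\left(\frac Sz+\frac R{z-1}\right)H-\frac{1}{z}H\circ S|_E,
\]
so it is again a polynomial. Its degree $d$ and leading coefficient $h$ satisfy $dh=(S+R)h-h\circ S|_E$. So $d$ is the difference of an eigenvalue of $S+R$ and an eigenvalue of $S$, which forces $d=0$. Then $H$ is the inclusion of $E$, and the differential equation reduces to $R|_E=0$.
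\end{proof}

By Lemma \ref{lem:spectrum}, the hypothesis holds on every weight space of $Y\otimes A\otimes Z$ for $Y,Z\in\cO_\Lambda$. Indeed, $\Omega_{12}$, $\Omega_{23}$, and $\Omega_{12}+\Omega_{23}$ each couple $A$ to another module. Since the weights of $A$ lie in $Q$, their eigenvalues lie in $\Gamma$.

\section{The Drinfeld category and the quantum supergroup}\label{sec:DK}

In this section, we fix a non-resonant group $\Lambda$ and prove Theorem \ref{intro:DK}. We first identify the $A$-modules in $\cD_\Lambda$ with the modules for some twisted bialgebra $N$. We then show that induction is an equivalence onto $\cZ(N)$, and finally we determine $N$. Associativity isomorphisms are suppressed when their explicit form is irrelevant.

\subsection{Modules for the dual Verma algebra}

By \eqref{eqn:Frobenius}, a $\g$-module map into $A_\lambda$ is determined by its restriction to weight $\lambda$. Evaluating on highest-weight vectors, we find that the maps $m_{\lambda,\mu}$ are associative in $\cD_\Lambda$, and that
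\begin{equation}\label{eqn:m}
m_{\lambda,\mu}\circ\Omega=(\lambda,\mu)\,m_{\lambda,\mu},\qquad m_{\mu,\lambda}\circ c_{A_\lambda,A_\mu}=\chi(\lambda,\mu)\,m_{\lambda,\mu}.
\end{equation}
So $A$ is a commutative algebra in $\cD_\Lambda$, and each $A_\lambda$ is a local $A$-module.

Let $\cB$ be the abelian category of right $A$-modules in $\cD_\Lambda$. We make each $Z\in\cB$ a left module by composing its action with $c_{A,Z}$. Then $\cB$ is monoidal under the right exact product $\otimes_A$. We use two standard consequences of the hexagon axioms (see \cite{Sch,CLR}):
\begin{enumerate}
\item[(A1)] Induction $I(X)=X\otimes A$ is monoidal and left adjoint to the forgetful functor. We have $I(X)\otimes_AZ\cong X\otimes Z$ and $Z\otimes_AI(X)\cong Z\otimes X$. Under these identifications, the maps $c_{Z,X}$ form a half-braiding on $I(X)$. This lifts $I$ to a braided tensor functor into the center of $\cB$.
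\item[(A2)] Since $A_\lambda$ is local, $c_{A_\lambda,Z}$ descends to a morphism $A_\lambda\otimes_AZ\to Z\otimes_AA_\lambda$ in $\cB$. For $Z=I(X)$, this morphism is the half-braiding of (A1).
\end{enumerate}

For $Y\in\cB$, let $F(Y)=Y^{\n_+}$ be the graded space of singular vectors.

\begin{lemma}\label{lem:filtration}
Every $Y\in\cB$ has a filtration $Y=Y^0\supset Y^1\supset\cdots$ by $A$-submodules whose non-zero quotients are of the form $A_\lambda$. It can be chosen so that, for each $\nu$, the module $Y^n$ has no weights in $\nu+Q_+$ for $n\gg0$. The functor $F$ is exact and faithful, and $\ch Y=\ch F(Y)\cdot\ch A$.
\end{lemma}
\begin{proof}
Let $\lambda$ be a maximal weight of $Y$. By \eqref{eqn:Frobenius}, a non-zero functional on $Y_\lambda$ defines a $\g$-module map $\pi:Y\to A_\lambda$. The two resulting maps $Y\otimes A\to A_\lambda$ agree on $(Y\otimes A)_\lambda=Y_\lambda\otimes v_0$ by the unit axiom, so $\pi$ is $A$-linear. It is surjective because its image contains $m_{\lambda,0}(v_\lambda\otimes A)=A_\lambda$.

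Now repeat this with $\ker\pi$. The weight spaces in $\nu+Q_+$ have finite total dimension, so they can be removed in finitely many steps. Treating the countably many weights $\nu$ of $Y$ in turn gives the filtration.

In the category of graded $\n_+$-modules, $\mathrm{Ext}^1(\CC_\nu,-)$ vanishes on each $A_\lambda$. It also vanishes on modules with no weights in $\nu+Q_+$. Hence it vanishes on every $Y\in\cB$, so $F$ is exact. The character formula now follows from $F(A_\lambda)=\CC v_\lambda$, and it implies that $F$ is faithful.
\end{proof}

\begin{lemma}\label{lem:invertible}
The map $m_{\lambda,\mu}$ induces an isomorphism $A_\lambda\otimes_AA_\mu\cong A_{\lambda+\mu}$ in $\cB$.
\end{lemma}
\begin{proof}
Let $p:A_\lambda\otimes A_\mu\to A_\lambda\otimes_AA_\mu$ be the projection. The surjection $m_{\lambda,\mu}$ factors through $p$ by associativity, so it is enough to show that $p$ factors through $m_{\lambda,\mu}$. On $A_\lambda\otimes A\otimes A_\mu$, consider
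\[
\psi_0=p\circ(m_{\lambda,0}\otimes\id),\qquad\psi_1=p\circ(\id\otimes m_{0,\mu}).
\]
The definition of $p$ gives $\psi_0=\psi_1\Phi$, and \eqref{eqn:m} gives $\psi_0\Omega_{12}=\psi_1\Omega_{23}=0$. So $\psi_0=\psi_1$ by Lemma \ref{lem:KZ}(1). This means that $p$ factors through the tensor product over $A$ formed in vector superspaces, which is $A_{\lambda+\mu}$.
\end{proof}

A tensor product of singular vectors is singular, so there are natural maps
\[
J_{Y,Z}:F(Y)\otimes F(Z)\longrightarrow F(Y\otimes_AZ).
\]
They are compatible with associativity because $\Phi$ fixes tensor products of singular vectors.

\begin{prop}\label{prop:J}
Each $J_{Y,Z}$ is an isomorphism. Thus $F$ is a tensor functor to graded vector spaces.
\end{prop}
\begin{proof}
The source of $J_{Y,Z}$ is exact in each variable, and the target is right exact. So surjectivity of $J_{Y,Z}$ is preserved by extensions in either variable. It holds for $Y=A_\lambda$ and $Z=A_\mu$ by Lemma \ref{lem:invertible}. Only finitely many steps of the filtrations in Lemma \ref{lem:filtration} contribute to a given weight, so $J_{Y,Z}$ is always surjective.

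If $Y=I(X)$, then $Y\otimes_AZ\cong X\otimes Z$. Both source and target then have character $\ch X\cdot\ch F(Z)$, so $J_{Y,Z}$ is bijective. A general $Y$ is the cokernel of a morphism $I(Y\otimes A)\to I(Y)$, and the claim follows by right exactness.
\end{proof}

From now on we use $J$ to identify $F(Y\otimes_AZ)$ with $F(Y)\otimes F(Z)$. Since $\Omega$ is scalar on tensor products of singular vectors, $F$ sends the morphism in (A2) to
\begin{equation}\label{eqn:central}
v_\lambda\otimes z\longmapsto\chi(\lambda,\mu)\,z\otimes v_\lambda\qquad(z\in F(Z)_\mu).
\end{equation}

\begin{prop}\label{prop:N}
There is a twisted bialgebra $N$ with $\ch N=\ch U(\n_-)$ such that $F$ lifts to a tensor equivalence $\cB\to\Mod(N)$. The $N$-module $F(I(M_\lambda))$ is free on the vector $w_\lambda\otimes v_0$.
\end{prop}
\begin{proof}
Set $P_\lambda=I(M_\lambda)$ and $p_\lambda=w_\lambda\otimes v_0$. By \eqref{eqn:Frobenius}, the pair $(P_\lambda,p_\lambda)$ represents the exact functor $F(-)_\lambda$. By Lemma \ref{lem:filtration}, $\ch F(P_\lambda)=\ch M_\lambda$.

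Let $N_{-\beta}$ be the space of natural endomorphisms $u$ of $F$ of weight $-\beta$ that satisfy
\begin{equation}\label{eqn:right}
u(y\otimes v_\mu)=uy\otimes v_\mu\quad\text{in }F(Y\otimes_AA_\mu)
\end{equation}
for all $Y$ and $\mu$. Let $N=\bigoplus_\beta N_{-\beta}$, an algebra under composition. The functors $-\otimes_AA_\mu$ are equivalences which compose according to Lemma \ref{lem:invertible}. Hence every natural map $F(-)_0\to F(-)_{-\beta}$ has a unique extension satisfying \eqref{eqn:right}. By Yoneda's lemma, $u\mapsto up_0$ is therefore an isomorphism $N\to F(P_0)$. The pair $(P_0\otimes_AA_\lambda,\,p_0\otimes v_\lambda)$ also represents $F(-)_\lambda$, so $F(P_\lambda)$ is free on $p_\lambda$.

It follows that $\Hom_\cB(P_\lambda,Y)=\Hom_N(F(P_\lambda),F(Y))$. Every object of $\cB$ has a presentation by bounded direct sums of the $P_\lambda$, and every object of $\Mod(N)$ has one by bounded direct sums of the $F(P_\lambda)$. Since $F$ is exact and preserves these sums, it is an equivalence.

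It remains to construct the coproduct. For $u\in N_{-\beta}$, naturality with respect to \eqref{eqn:central}, combined with \eqref{eqn:right}, gives
\begin{equation}\label{eqn:left}
u(v_\lambda\otimes z)=\chi(\lambda,\beta)\,v_\lambda\otimes uz.
\end{equation}
Define $\Delta(u)=\sum u'\otimes u''$ by $u(p_0\otimes p_0)=\sum u'p_0\otimes u''p_0$. By naturality, \eqref{eqn:twisted} holds when $y$ and $z$ have weight zero. In general, invertibility of $A_\lambda$ and $A_\mu$ lets us write $y=v_\lambda\otimes y_0$ and $z=z_0\otimes v_\mu$ with $y_0$ and $z_0$ of weight zero. Then \eqref{eqn:right} and \eqref{eqn:left} yield
\[
u(y\otimes z)=\chi(\lambda,\beta)\sum v_\lambda\otimes u'y_0\otimes u''z_0\otimes v_\mu=\sum\chi(\lambda,\beta'')\,u'y\otimes u''z.
\]
Evaluating $u$ on $p_0\otimes p_0\otimes p_0$ shows that $\Delta$ is coassociative. Evaluating on $p_0\otimes v_0$ and $v_0\otimes p_0$ shows that it is counital.
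\end{proof}

\subsection{The induction functor}

By (A1), (A2), and \eqref{eqn:central}, the half-braiding on $I(X)$ satisfies \eqref{eqn:relative}. So we have an exact braided tensor functor
\[
G:\cD_\Lambda\longrightarrow\cZ(N),\qquad G(X)=F(I(X))=(X\otimes A)^{\n_+}.
\]
By Lemma \ref{lem:filtration}, $\ch G(X)=\ch X$. In particular, $G$ is faithful.

\begin{prop}\label{prop:full}
The functor $G$ is full.
\end{prop}
\begin{proof}
A morphism $G(X)\to G(Y)$ is an $A$-linear map $I(X)\to I(Y)$ that commutes with the half-braidings. Let $\varphi:X\to Y\otimes A$ be the corresponding $\g$-module map. We must show that $\varphi(X)\subset Y\otimes v_0$.

Take $W=M_0$. Compatibility with the half-braidings at $I(W)$ says that
\[
(\id_Y\otimes c_{A,W})\circ(\varphi\otimes\id_W)\circ c_{W,X}=(c_{W,Y}\otimes\id_A)\circ(\id_W\otimes\varphi).
\]
Compose both sides with $\id_Y\otimes c_{W,A}$. By the hexagon axiom and naturality, the right side becomes $(\varphi\otimes\id_W)\circ c_{W,X}$. Cancelling $c_{W,X}$ and restoring the associator on $Y\otimes A\otimes W$, we get
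\[
e^{2\pi i\Omega_{23}/\kappa}\circ\Phi\circ(\varphi\otimes\id_W)=\Phi\circ(\varphi\otimes\id_W).
\]
No eigenvalue of $\Omega_{23}/\kappa$ is a non-zero integer, so $\Omega_{23}\Phi$ annihilates $\varphi(X)\otimes W$.

Now let $X'=\sum_{j\geq0}(C_Y^j\otimes\id)\varphi(X)$. This is a $\g$-submodule of $Y\otimes A$, so it is stable under $C_{Y\otimes A}$. We have $C_A=0$ by \eqref{eqn:Frobenius}, and thus \eqref{eqn:Omega} shows that $X'$ is stable under $\Omega$. Since $C_Y$ commutes with $\Phi$ and $\Omega_{23}$, we also have $\Omega_{23}\Phi(X'\otimes W)=0$. Applying Lemma \ref{lem:KZ}(2) to each weight space of $X'\otimes W$ gives
\[
\Omega_{23}(X'\otimes W)=0.
\]

Let $\{x_a\}$ and $\{x^a\}$ be dual homogeneous bases of $\n_+$ and $\n_-$. For $t\in X'$, we obtain
\[
0=\Omega_{23}(t\otimes w_0)=\sum_a\pm(\id\otimes x_a)t\otimes x^aw_0.
\]
The vectors $x^aw_0$ are linearly independent, so $t\in Y\otimes A^{\n_+}=Y\otimes v_0$.
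\end{proof}

By Proposition \ref{prop:N} and (D1), $G(M_\lambda)$ is a Verma module. So full faithfulness implies that for all $X\in\cD_\Lambda$,
\begin{equation}\label{eqn:singular}
\text{the space of singular vectors of }G(X)\text{ is }X^{\n_+}\otimes v_0.
\end{equation}

\begin{prop}\label{prop:surjective}
For $Y\in\cB$, viewed as an object of $\cD_\Lambda$, we have $G(Y)\cong\Coind F(Y)$. Consequently, $G$ is an equivalence.
\end{prop}
\begin{proof}
The action $I(Y)\to Y$ gives an $N$-linear map $\varepsilon:G(Y)\to F(Y)$. By adjunction, $\varepsilon$ factors through a morphism $\eta:G(Y)\to\Coind F(Y)$ in $\cZ(N)$. Since $\varepsilon(y\otimes v_0)=y$, \eqref{eqn:singular} shows that $\ker\eta$ contains no non-zero singular vector. Thus $\eta$ is injective. By Lemma \ref{lem:filtration} and (D2), its source and target both have character $\ch F(Y)\cdot\ch A$, so it is an isomorphism.

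Every object $Z$ of $\cZ(N)$ embeds in $\Coind(Z)$, which lies in the essential image of $G$ by Proposition \ref{prop:N} and the above. Applying this also to the cokernel, we see that $Z$ is the kernel of a morphism between objects in the image. Since $G$ is exact and full, $Z$ lies in the essential image.
\end{proof}

We can now identify $N$ and prove the main theorem of this section:

\begin{theorem}\label{thm:DK}
If $\Lambda$ is non-resonant, then $N\cong U_q^-$. Thus $G:\cD_\Lambda\to\cO_{q,\Lambda}$ is a character-preserving braided tensor equivalence.
\end{theorem}
\begin{proof}
The spaces $N_{-\alpha_i}$ are one dimensional by Proposition \ref{prop:N}. So we need to show that $N$ and $N^+$ are generated in height one. Let $\mathfrak{m}\subset N$ and $\mathfrak{m}^+\subset N^+$ be the augmentation ideals.

Let $X$ be the kernel of $M_0\to\CC$, so that $G(X)=\mathfrak{m}$ as an $N$-module. Then
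\[
(\mathfrak{m}/\mathfrak{m}^2)_\lambda^*=\Hom_N(G(X),\CC_\lambda)=\Hom_\cB(I(X),A_\lambda)=\Hom_\g(X,A_\lambda)=(X/\n_-X)_\lambda^*.
\]
The space $X/\n_-X=\n_-/[\n_-,\n_-]$ has only the weights $-\alpha_i$, so $N$ is generated in height one.

Next, $G(A)\cong(N^+)^*$ by Proposition \ref{prop:surjective}. So the singular vectors of $G(A/\CC v_0)$ form the graded dual of $\mathfrak{m}^+/(\mathfrak{m}^+)^2$. In the same way, the singular vectors of $A/\CC v_0$ form the graded dual of $\n_+/[\n_+,\n_+]$. These two spaces are isomorphic by \eqref{eqn:singular}, so $N^+$ is generated in height one.
\end{proof}

\begin{remark}\label{rem:compatible}
The graded space $G(X)$, the maps $J$, and the half-braidings are defined without reference to $\Lambda$. The same is true of the action of $N\cong F(P_0)$, since by \eqref{eqn:right} its action on $F(Y)_\mu$ is read off from $F(Y\otimes_AA_{-\mu})_0$. So once we fix generators $f_i\in F(P_0)_{-\alpha_i}$, the equivalence for $\Lambda$ restricts to the equivalence for any smaller weight group.
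\end{remark}

An equivalence preserves simple objects, so we obtain a consequence that does not involve tensor structure:

\begin{cor}
Suppose that all $(\alpha_i,\alpha_j)$ and $(\lambda,\alpha_i)$ are rational, and that $\kappa\notin\QQ$. Then $\ch U_q^-=\ch U(\n_-)$, and the simple modules of highest weight $\lambda$ for $\g$ and for $U_q(\g)$ have the same character.
\end{cor}

For integrable modules over Kac--Moody algebras, results of this kind are due to Lusztig and Tanisaki.

\section{Tensor categories for affine vertex operator superalgebras}

In this section, $\g$ and $\kappa$ are as in Theorem \ref{intro:main}, except in the final remark. We construct the tensor category $\KL^\kappa(\g)$, compare its non-resonant subcategories with Drinfeld categories, and then treat the resonant weights.

\subsection{\texorpdfstring{$C_1$}{C1}-cofinite weight modules}

Let $V=V^\kappa(\g)$ be the universal affine vertex operator superalgebra for the bilinear form
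\[
\kappa(x,y)-\tfrac12\,\mathrm{str}(\mathrm{ad}\,x\,\mathrm{ad}\,y),
\]
with the Sugawara conformal vector. For simple $\g$ this is level $k=\kappa-h^\vee$. By a $V$-module we mean a grading-restricted generalized module. On vectors annihilated by $t\g[t]$, the operator $L_0$ acts as $C/2\kappa$. For a finite-dimensional weight module $M$ of $\g$, we denote the induced Weyl module by $\widehat M$. It is $C_1$-cofinite.

Let $\mathsf{P}\subset\h^*$ be the group of weights that are integral on all even coroots. The weights of all modules in $\KL^\kappa(\g)$ lie in $\mathsf{P}$. For a group $\Lambda$ with $Q\subset\Lambda\subset\mathsf{P}$, let $\KL_\Lambda\subset\KL^\kappa(\g)$ be the full subcategory of modules with weights in $\Lambda$.

If the even roots span $\QQ Q$ (type II), then $\mathsf{P}$ itself is non-resonant. Otherwise (type I), $\g$ is $\gl(m|n)$, $\sll(m|n)$, or $\osp(2|2n)$, and $\QQ Q$ is spanned by the even roots together with one odd root $\gamma$. In this case we define
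\[
\deg\lambda=(\lambda,\gamma)+\QQ\in T:=\CC/\QQ\qquad(\lambda\in\mathsf{P}),
\]
and we let $\tau\in T$ be the non-zero class of $\kappa$. We call a $\QQ$-subspace of $T$ \textit{good} if it does not contain $\tau$. The weights in $\mathsf{P}$ whose degrees lie in a given good subspace form a non-resonant group.

\begin{lemma}\label{lem:Weyl}
If $\Lambda$ is non-resonant, then $M\mapsto\widehat M$ is an equivalence from the finite-dimensional modules in $\cO_\Lambda$ to $\KL_\Lambda$. The contragredient of $\widehat M$ is $\widehat{M^*}$. In particular, $V$ is simple.
\end{lemma}
\begin{proof}
Let $W$ be a $V$-module with semisimple $\h$-action and weights in a coset $\lambda+Q\subset\Lambda$. Set
\[
\Xi=\frac{(\lambda,\lambda+2\rho)}{2\kappa}+\frac{\Gamma}{\kappa}.
\]
The sets $\Xi+n$ for $n\in\ZZ$ are disjoint. Let $W(n)$ be the sum of the generalized $L_0$-eigenspaces with eigenvalues in $\Xi+n$. By Lemma \ref{lem:spectrum}, the vectors annihilated by $t\g[t]$ lie in $W(0)$. Every non-zero homogeneous vector is carried to a non-zero such vector by $U(t\g[t])$. Hence $W=\bigoplus_{n\geq0}W(n)$ and $W(0)=W^{t\g[t]}$.

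So $W\mapsto W(0)$ is exact and vanishes only on the zero module. If $W(0)$ is finite dimensional, it follows that the kernel and cokernel of $\widehat{W(0)}\to W$ vanish. This applies when $W$ is $C_1$-cofinite, since $C_1(W)\subset\bigoplus_{n>0}W(n)$. It also applies to the contragredient of $\widehat M$, whose space of $t\g[t]$-invariants is $M^*$. Finally, $\Hom_V(\widehat M,W)=\Hom_\g(M,W^{t\g[t]})$ gives full faithfulness.
\end{proof}

\begin{prop}\label{prop:HLZ}
Every module in $\KL^\kappa(\g)$ has finite length, and $\KL^\kappa(\g)$ is an abelian braided tensor category with the structure of \cite{HLZ}.
\end{prop}
\begin{proof}
A module in $\KL^\kappa(\g)$ is generated by a finite-dimensional $\g[t]$-submodule. So it has a finite filtration by quotients of Weyl modules $\widehat M$ with $M$ simple, say of highest weight $\lambda$. By Lemma \ref{lem:Weyl}, $\widehat M$ is simple unless $\g$ has type I and $\deg\lambda=s\tau$ for some $s\in\QQ^\times$.

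In that case, let $j:\QQ Q\to\QQ$ be the linear function that vanishes on the even roots and has $j(\gamma)=1$. Consider a non-zero subquotient of $\widehat M$ whose lowest conformal weight exceeds that of $M$ by $n$. Its lowest conformal weight space contains a singular vector of some weight $\lambda+\beta$, and computing $L_0$ on this vector gives
\[
2\kappa n=2(\lambda,\beta)+(\beta,\beta+2\rho).
\]
Reducing modulo $\QQ$, we get $n=s\,j(\beta)$. Each odd mode occurs at most once in a PBW monomial, so $|j(\beta)|=O(1+\sqrt n)$. Hence $n$ is bounded independently of the subquotient. The conformal weight spaces of $\widehat M$ are finite dimensional, so $\widehat M$ has finite length.

Conversely, simple modules are quotients of Weyl modules, so finite-length weight modules are $C_1$-cofinite. Thus $\KL^\kappa(\g)$ is closed under contragredients. It contains $V$ and is closed under finite direct sums and quotients. It is also closed under the tensor product of $C_1$-cofinite modules, because the surjective tensor product intertwining operator adds $\h$-weights. By \cite[Theorem 2.25 and the subsequent remark]{CMOY}, any full subcategory of $C_1$-cofinite modules with these properties is abelian and has the braided tensor category structure of \cite{HLZ}.
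\end{proof}

\subsection{Tensor structure for non-resonant weights}

The comparison with the Drinfeld category follows the usual argument for Lie algebras \cite{KL}. We include it to fix conventions.

\begin{prop}\label{prop:comparison}
If $\Lambda$ is non-resonant, then $M\mapsto\widehat M$ is a braided tensor equivalence from the finite-dimensional modules in $\cD_\Lambda$ to $\KL_\Lambda$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:Weyl}, $\widehat M_3$ is the contragredient of $\widehat{M_3^*}$. Since the currents generate $V$, intertwining operators of type $\binom{\widehat M_3}{\widehat M_1\,\widehat M_2}$ correspond, by evaluation at $1$, to functionals on $\widehat{M_3^*}\otimes\widehat M_1\otimes\widehat M_2$ that are invariant under $\g\otimes\CC[t,t^{-1},(t-1)^{-1}]$. All three modules are induced, and rational functions with prescribed polar parts exist and are unique up to constants. So these functionals correspond by restriction to maps $\varphi\in\Hom_\g(M_1\otimes M_2,M_3)$, as in \cite[Section 13.3]{FBZ}.

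By $L_0$-conjugation, the component of $\cY(m_1,x)m_2$ in $M_3$ is
\[
\varphi\big(x^{\Omega/\kappa}(m_1\otimes m_2)\big).
\]
It follows that $\widehat M_1\boxtimes\widehat M_2=\widehat{M_1\otimes M_2}$, with tensor product intertwining operator given by $\varphi=\id$. On the top spaces, the unit isomorphisms are then the usual ones. The braiding is defined by skew-symmetry with $x\mapsto e^{\pi i}x$, so it restricts to $\mathsf{s}\circ e^{\pi i\Omega/\kappa}$.

For associativity, take the components in $M_1\otimes M_2\otimes M_3$ of
\[
\cY(\cY(m_1,z)m_2,1-z)m_3\qquad\text{and}\qquad\cY(m_1,1)\cY(m_2,1-z)m_3.
\]
As operator-valued functions $\Xi(z)$, both solve the KZ equation
\[
\kappa\,\Xi'=\Xi\left(\frac{\Omega_{12}}{z}+\frac{\Omega_{23}}{z-1}\right).
\]
Their expansions have the forms $z^{\Omega_{12}/\kappa}(\id+O(z))$ and $(1-z)^{\Omega_{23}/\kappa}(\id+O(1-z))$, respectively. So they equal $\Psi_0^{-1}$ and $\Psi_1^{-1}$ for $S=-\Omega_{12}/\kappa$ and $R=-\Omega_{23}/\kappa$. The associativity isomorphism that carries the iterate to the product therefore restricts to $\Psi_1^{-1}\Psi_0=\Phi$.
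\end{proof}

\subsection{Extension to resonant weights}

In type I, both $\KL^\kappa(\g)$ and $\cC_q(\g)$ are graded by the infinite-dimensional $\QQ$-vector space $T$. We now show that the degrees in good subspaces determine the entire category.

In this subsection, $\cU=\bigoplus_{a\in T}\cU_a$ and $\cU'=\bigoplus_{a\in T}\cU'_a$ are $T$-graded abelian braided monoidal categories with simple units and right exact tensor products. If $K$ is a non-zero rigid object, then tensoring with $K$ on either side is exact. It is also faithful, because the evaluation $K^*\otimes K\to\mathbf{1}$ is an epimorphism.

\begin{lemma}\label{lem:Morita}
Suppose that $\cU_a$ contains a non-zero rigid object. Then $X\mapsto-\otimes X$ is an equivalence from $\cU_b$ to the category of right exact left $\cU_0$-module functors $\cU_a\to\cU_{a+b}$.
\end{lemma}
\begin{proof}
Let $K\in\cU_a$ be non-zero and rigid, and let $E$ be the algebra $K\otimes K^*$ in $\cU_0$. The functors $-\otimes K^*$ and $K\otimes-$ are exact, faithful right adjoints, so the Barr--Beck theorem applies to them. The first identifies $\cU_a$ with the right $E$-modules in $\cU_0$, sending $K$ to $E$. The second identifies $\cU_b$ with the left $E$-modules in $\cU_{a+b}$.

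Every right $E$-module $M$ is the coequalizer of $M\otimes E\otimes E\rightrightarrows M\otimes E$. So evaluation at $K$ identifies right exact module functors with left $E$-modules in $\cU_{a+b}$, with inverse $Z\mapsto-\otimes_EZ$. It sends $-\otimes X$ to $K\otimes X$, which proves the lemma.
\end{proof}

\begin{prop}\label{prop:extension}
Suppose that $\cU'$ is rigid and that each $\cU'_a$ is non-zero. Suppose that for each good subspace $T_0\subset T$ we have a degree-preserving braided tensor equivalence
\[
(G,J):\bigoplus_{a\in T_0}\cU_a\longrightarrow\bigoplus_{a\in T_0}\cU'_a,
\]
and that these are compatible with restriction to smaller subspaces. Then $\cU$ and $\cU'$ are braided tensor equivalent.
\end{prop}
\begin{proof}
At each step, finitely many homogeneous objects $X,Y,\dots$ of arbitrary degrees are under consideration. Let $B\subset T$ be the span of their degrees and $\tau$. We call a tuple $(a_1,\dots,a_k)$ \textit{generic} if it is linearly independent modulo $B$. Then $a_1+b_1,\dots,a_k+b_k$ span a good subspace for all $b_i\in B$. Since $T$ is infinite dimensional, further generic elements can always be chosen.

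\textbf{Step 1: The functor.} Let $X\in\cU_b$ and let $a$ be generic. Then $G$ is a module equivalence on both $\cU_a$ and $\cU_{a+b}$. Applying Lemma \ref{lem:Morita} in $\cU$ and in $\cU'$, we get an equivalence $G_a:\cU_b\to\cU'_b$ and natural isomorphisms of module functors
\[
j_{K,X}:G(K)\otimes G_a(X)\longrightarrow G(K\otimes X),\qquad K\in\cU_a.
\]

Let $(a,a')$ be a generic pair. For $K\in\cU_a$ and $L\in\cU_{a'-a}$, the maps $j$ and $J$ give
\begin{align*}
G(L)\otimes G(K)\otimes G_a(X)&\cong G(L)\otimes G(K\otimes X)\cong G(L\otimes K\otimes X)\\
&\cong G(L\otimes K)\otimes G_{a'}(X)\cong G(L)\otimes G(K)\otimes G_{a'}(X).
\end{align*}
This is an isomorphism of module functors in $L$, so by Lemma \ref{lem:Morita} it equals $\id\otimes\theta_K$ for a unique $\theta_K$. For $M\in\cU_0$, the pairs $(L\otimes M,K)$ and $(L,M\otimes K)$ give the same composite. Thus $\theta_K$ is an isomorphism of module functors in $K$, and so $\theta_K=\id\otimes\theta_{a',a}$ for a unique natural isomorphism $\theta_{a',a}:G_a\to G_{a'}$.

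For a generic triple $(a,a',a'')$, we apply this construction to $L'\otimes L\otimes K$ with $L'\in\cU_{a''-a'}$. Associativity of $J$ then gives
\[
\theta_{a'',a'}\circ\theta_{a',a}=\theta_{a'',a}.
\]
Fix a generic $a_0$ and define $G=G_{a_0}$ on $\cU_b$. Identify this functor with each $G_a$ by $\theta_{a,e}\circ\theta_{e,a_0}$, where $e$ lies outside the span of $B$, $a$, and $a_0$. Comparing two choices of $e$ with a third one, the last identity shows that the identification does not depend on $e$. It also shows that these identifications are compatible with all $\theta_{a',a}$.

We now have $j_{K,X}:G(K)\otimes G(X)\to G(K\otimes X)$ for every $K$ of generic degree, and
\begin{equation}\label{eqn:j}
j_{L\otimes K,X}\circ(J_{L,K}\otimes\id)=J_{L,K\otimes X}\circ(\id\otimes j_{K,X})
\end{equation}
whenever $\deg L=0$ or the pair $(\deg L,\deg K)$ is generic. If $\QQ b$ is good, we may and do take $G$ to be the given functor on $\cU_b$, with $j=J$.

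\textbf{Step 2: The tensor structure.} For homogeneous $X$ and $Y$, and for $K$ of generic degree $a$, consider
\[
j_{K,X\otimes Y}^{-1}\circ j_{K\otimes X,Y}\circ(j_{K,X}\otimes\id):G(K)\otimes G(X)\otimes G(Y)\longrightarrow G(K)\otimes G(X\otimes Y).
\]
By Lemma \ref{lem:Morita}, this equals $\id\otimes J_{X,Y}$ for a unique natural isomorphism $J_{X,Y}$. Replacing $K$ by $L\otimes K$ and using \eqref{eqn:j} three times, we see that $J_{X,Y}$ is the same for both members of a generic pair $(a,a')$. So it does not depend on $a$. It agrees with the given $J_{X,Y}$ when the degrees of $X$ and $Y$ span a good subspace.

Consider the two resulting maps $G(X)\otimes G(Y)\otimes G(Z)\to G(X\otimes Y\otimes Z)$. After tensoring on the left with $G(K)$, both become
\[
j_{K,X\otimes Y\otimes Z}^{-1}\circ j_{K\otimes X\otimes Y,Z}\circ(j_{K\otimes X,Y}\otimes\id)\circ(j_{K,X}\otimes\id\otimes\id).
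\]
So they are equal, and $(G,J)$ is a tensor equivalence $\cU\to\cU'$.

\textbf{Step 3: The braiding.} Call a pair $(X,Y)$ \textit{compatible} if $(G,J)$ preserves $c_{X,Y}$. Let $K$ be non-zero and rigid. By the hexagon axiom and faithfulness of $G(K)\otimes-$, if $(K,Y)$ and $(K\otimes X,Y)$ are compatible, then so is $(X,Y)$. The same holds in the second variable.

Now choose non-zero $K$ and $L$ whose degrees form a generic pair. Each of
\[
(K,L),\qquad(K,L\otimes Y),\qquad(K\otimes X,L),\qquad(K\otimes X,L\otimes Y)
\]
has degrees in a good subspace and is therefore compatible. Hence $(K,Y)$ and $(K\otimes X,Y)$ are compatible, and then so is $(X,Y)$.
\end{proof}

\subsection{The Kazhdan--Lusztig correspondence}

Combining the above results, we obtain the main theorem:

\begin{theorem}\label{thm:main}
Let $\g$ be as in \eqref{eqn:list}. Assume that $\kappa\notin\QQ$, and that $\kappa\notin\QQ+\QQ\alpha$ if $\g=D(2,1;\alpha)$. Then $\KL^\kappa(\g)$ is braided tensor equivalent to $\cC_q(\g)$. In particular, $\KL^\kappa(\g)$ is rigid.
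\end{theorem}
\begin{proof}
The equivalence in Theorem \ref{thm:DK} preserves characters, so it restricts to an equivalence between the subcategories of finite-dimensional modules. Together with Proposition \ref{prop:comparison}, it identifies $\KL_\Lambda$ with the subcategory of $\cC_q(\g)$ with weights in $\Lambda$, for each non-resonant $\Lambda\subset\mathsf{P}$. In type II we take $\Lambda=\mathsf{P}$.

In type I, we get an equivalence for every good subspace of $T$, and these are compatible by Remark \ref{rem:compatible}. The unit of $\KL^\kappa(\g)$ is simple by Lemma \ref{lem:Weyl}, and $\boxtimes$ is right exact by its universal property. The category $\cC_q(\g)$ is rigid because $U_q(\g)$ has an antipode.

It remains to see that $\cC_q(\g)$ is non-zero in every degree. Choose $\omega\in\h^*$ orthogonal to the even roots with $(\omega,\gamma)=1$. For $x\in\CC$, the weight $x\omega$ is a character of the even part of $\g$, and the induced $\g$-module is finite dimensional of degree $x+\QQ$. This gives a non-zero object of $\cC_q(\g)$ in each degree that spans a good subspace. Every degree is a sum of two such degrees, so tensor products give the rest. Proposition \ref{prop:extension} now completes the proof.
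\end{proof}

\begin{remark}\label{rem:sharp}
Let $\g$ be $\sll(m|n)$ with $m,n\geq2$ and $m\neq n$, or $\osp(m|2n)$ with $m\geq3$, or $F(4)$, or $G(3)$. By \cite{GK,HR}, $V^\kappa(\g)$ is not simple if $\kappa/(\beta,\beta)\in\QQ_{\geq0}$ for some even root $\beta$. These superalgebras have even roots of both positive and negative squared length. So for every $\kappa\in\QQ^\times$, the unit object of $\KL^\kappa(\g)$ has a non-zero proper quotient. This cannot happen in a category of finite-dimensional modules for a Hopf superalgebra. Thus for these $\g$, the correspondence of Theorem \ref{thm:main} holds at a non-critical level if and only if $\kappa\notin\QQ$.
\end{remark}

\end{document}
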